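\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{THEOREM}[section]
\newtheorem{lemma}{LEMMA}[section]
\newtheorem{corollary}{COROLLARY}[section]
\theoremstyle{definition}
\newtheorem{definition}{DEFINITION}[section]
\newcommand{\G}{\mathcal{G}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\bl}{\bar\lambda}
\newcommand{\bm}{\bar\mu}

\begin{document}

\begin{center}
{\LARGE\bf Three Conducting Phases in the Plane:\\[2mm]
Explicit Optimal Bounds, Microstructures and Application}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
We determine explicitly all effective tensors of planar composites of three isotropic conductors, for arbitrary finite positive conductivities and arbitrary volume fractions. The solution has four main features. $(1)$ The boundary of this set is given by formulas containing one elliptic integral of the first kind. $(2)$ For isotropic composites, we obtain the optimal replacement of the Hashin--Shtrikman bounds wherever these are not attained. $(3)$ The new extremal composites are laminates of infinite rank. Finite rank is not enough, and the optimal bounds are not algebraic. $(4)$ The bounds hold for all microstructures, with no assumption on their fields. They come from a translation whose parameter varies with the local field.
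\end{abstract}

\section{Introduction}

We start from the definition of $H$-convergence \cite{T}. Uniformly bounded and elliptic symmetric matrix fields $A^\epsilon$ on a bounded open set $\Omega\subset\mathbb R^2$ $H$-converge to $A^*$ if $A^\epsilon\nabla u^\epsilon\rightharpoonup A^*\nabla u$ in $L^2$ whenever $u^\epsilon\rightharpoonup u$ in $H^1$ and $\operatorname{div}(A^\epsilon\nabla u^\epsilon)$ converges strongly in $H^{-1}$. We take
\[
A^\epsilon=(a_1\chi_1^\epsilon+a_2\chi_2^\epsilon+a_3\chi_3^\epsilon)I,\qquad 0<a_1<a_2<a_3<\infty,
\]
where the $\chi_l^\epsilon$ are the characteristic functions of a partition, with weak* limits $\theta_l$. The \emph{G-closure problem} asks for the set $\G_\theta$ of possible values of $A^*$ at given proportions $\theta=(\theta_1,\theta_2,\theta_3)$.

Our starting point is the work of Ghosh and Vanninathan \cite{GV} on two interacting two-phase microstructures $A^\epsilon,B^\epsilon$. Their relative limit $B^\#$ is the first-order term in $t$ of the $H$-limit of $A^\epsilon+tB^\epsilon$. When one microstructure is nested in the other, as in their extremal constructions, this medium has three phases. Here we solve the three-phase problem itself in the plane, at arbitrary contrast. No result of \cite{GV} is used.

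Let us describe what is known. For two phases, $\G_\theta$ was found by Lurie and Cherkaev \cite{LC} and by Murat and Tartar \cite{MT}. For three phases, the lower bound of Hashin and Shtrikman \cite{HS} on isotropic composites is the number $\sigma_{HS}$ given by
\[
\frac1{\sigma_{HS}+a_1}=\sum_l\frac{\theta_l}{a_l+a_1}.
\]
Milton \cite{M81} showed that it is attained when $\theta_1$ is large enough. It cannot always be attained, since it still depends on $a_1$ as $\theta_1\to0$. Gibiansky and Sigmund \cite{GS} attained it under the condition
\begin{equation}\label{GS}
\theta_1\ \ge\ 2\Theta(\sqrt{\theta_2}-\theta_2),\qquad \Theta=\frac{a_1(a_3-a_2)}{(a_1+a_2)(a_3-a_1)}.
\end{equation}
Albin, Cherkaev and Nesi \cite{ACN} attained an arc of the corresponding anisotropic bound. Improved bounds are due to Nesi \cite{N} and to Albin, Conti and Nesi \cite{ACoN}. For an ideal conductor, $a_3=\infty$, Cherkaev \cite{C} solved the isotropic problem, and Cherkaev and Zhang \cite{CZ} studied the anisotropic one. The recent three-dimensional work of Cherkaev and Gibiansky \cite{CG} also assumes $a_3=\infty$. Algebraic formulas and optimizers of finite rank were proposed in \cite{C} for finite $a_3$ as well. Theorem \ref{thm3} shows that such a description cannot be exact when \eqref{GS} fails.

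We single out three points of the present work.

The first is the answer. Theorem \ref{thm1} describes $\G_\theta$ for all data, and Theorem \ref{thm2} gives the optimal isotropic bounds.

The second is the microstructure. We begin with a simple laminate of phases 1 and 3. We enlarge it by infinitely many thin layers, using phase 2 in one direction and phase 1 or 3 in the other. This is a differential scheme in the sense of Norris \cite{No}, and it contains the T-shaped laminates of \cite{ACN} as the case of no growth. The optimal rates of growth are governed by a linear differential system, which we integrate.

The third is the proof of the bounds. The translation method subtracts a fixed multiple of the determinant from the energy. We use a whole family of translations, one for each stage of the growth, and let the local field select among them. Two inequalities for gradients control the resulting error. One is a variant of an inequality of \v Sver\'ak \cite{S92}. The other is a form of the quasiconvexity of the function of Burkholder and \v Sver\'ak \cite{B,S90}, which Guerra \cite{Gu} established on symmetric matrices and which is closely tied to the recently proved Iwaniec conjecture \cite{Iw}. We claim no novelty for these two tools. We prove them by a decomposition of Brezis--Strauss type \cite{BS}, used in the manner of Ouyang, Spector and Stockdale \cite{OSS}.

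Section \ref{s2} collects the properties of $\G_\theta$ that we need, and Section \ref{s3} states the results. The microstructures are built in Section \ref{s4} and the bounds are proved in Section \ref{s5}. Section \ref{s6} completes the proofs, and Section \ref{s7} gives an application. Higher dimensions and more than three phases are not treated.

\section{The set $\G_\theta$ and its properties}\label{s2}

For a probability vector $m=(m_1,m_2,m_3)$, let $\G_m$ be the closure of the set of effective tensors of periodic mixtures with proportions $m$. We use the following classical facts \cite{A,M,R,T}.
\begin{itemize}
\item[(P1)] $A^*$ is an $H$-limit with local proportions $m(x)$ if and only if $A^*(x)\in\G_{m(x)}$ a.e.
\item[(P2)] $\G_m$ is invariant under rotations. The eigenvalues of its elements lie between $\underline a=(\sum m_l/a_l)^{-1}$ and $\overline a=\sum m_la_l$, and $\diag(\overline a,\underline a)\in\G_m$.
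\item[(P3)] The set of all $(1/\sigma_1,\sigma_2,m)$ with $\diag(\sigma_1,\sigma_2)\in\G_m$ is convex. Convex combinations correspond to lamination with normal $e_1$. The same holds with the two directions exchanged.
\item[(P4)] The map $A\mapsto A/\det A$ takes $\G_m$ onto the corresponding set for the \emph{dual data}: conductivities $(1/a_3,1/a_2,1/a_1)$ in proportions $(m_3,m_2,m_1)$.
\end{itemize}

\begin{definition}
A state $(\lambda,\mu;m)$ with $\lambda,\mu>0$ is \emph{adapted} to a triple of numbers $(P,Q,\kappa)$ if
\begin{equation}\label{adapted}
\diag\Big(\frac{Q-\kappa\mu}{\lambda},\ \frac{P-\kappa\lambda}{\mu}\Big)\in\G_m .
\end{equation}
\end{definition}

One should think of $\lambda,\mu$ as the mean fields in the directions $e_1,e_2$. Pure phase $l$ gives an adapted state at any positive solution of
\begin{equation}\label{pure}
a_l\lambda_l+\kappa\mu_l=Q,\qquad a_l\mu_l+\kappa\lambda_l=P.
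\end{equation}
For $0\le\kappa<a_l$ the solution is
\begin{equation}\label{sr}
\lambda_l=s_l-r_l,\quad \mu_l=s_l+r_l,\qquad s_l=\frac{P+Q}{2(a_l+\kappa)},\quad r_l=\frac{P-Q}{2(a_l-\kappa)}.
\end{equation}

\begin{lemma}[Mixing]\label{mix}
If two states adapted to $(P,Q,\kappa)$ have the same $\lambda$ or the same $\mu$, then their convex combinations are adapted. If $P=Q$ and $(\lambda,\mu;m)$ is adapted, so is $(\mu,\lambda;m)$.
\end{lemma}

\begin{proof}
For fixed $\mu$, the entries of \eqref{adapted} have $1/\sigma_1$ and $\sigma_2$ affine in $\lambda$, so (P3) applies. The case of fixed $\lambda$ is symmetric. For the last assertion, rotate by a right angle.
\end{proof}

\section{Statement of Main Results}\label{s3}

Throughout, $\theta_1,\theta_2,\theta_3>0$. We first define a curve $L(k)$, $0<k<a_1$, in the plane of eigenvalues.

\paragraph{Choice of the phases.} Put
\[
\rho=\rho(k)=\frac{(a_3-a_2)(a_1a_2-k^2)}{(a_2-a_1)(a_2a_3-k^2)},\qquad
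(j,j',\nu)=\begin{cases}(3,1,+1)&\text{if }\theta_1\le\rho\theta_3,\\ (1,3,-1)&\text{if }\theta_1>\rho\theta_3,\end{cases}
\]
and $b=a_j$. The function $\rho$ is strictly decreasing.

\paragraph{The fields.} Let
\[
u_\pm=\frac{(a_1\pm k)(a_3\pm k)}{\sqrt{(a_2\pm k)(b\pm k)}},\qquad C=\sqrt{u_+^2+u_-^2},\qquad \Delta(\kappa)=\sqrt{(a_2^2-\kappa^2)(b^2-\kappa^2)}.
\]
For $0\le\kappa<\min(a_2,b)$, define $P(\kappa)$ and $Q(\kappa)$ by
\begin{equation}\label{PQ}
\begin{gathered}
\phi(\kappa)=\arctan\frac{u_-}{u_+}-\frac{b-a_2}{2}\int_k^\kappa\frac{dt}{\Delta(t)},\\
P+Q=C\sqrt{(a_2+\kappa)(b+\kappa)}\,\cos\phi,\qquad P-Q=C\sqrt{(a_2-\kappa)(b-\kappa)}\,\sin\phi .
\end{gathered}
\end{equation}
Using \eqref{sr}, set
\[
\alpha=\lambda_j,\qquad\beta=\mu_2,\qquad \xi=\lambda_2-\alpha,\qquad\eta=\beta-\mu_j .
\]

\paragraph{The volumes.} Put $w(k)=(1+\rho)\min(\theta_1/\rho,\theta_3)$ and
\begin{equation}\label{w}
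w(\kappa)=w(k)\frac{(\xi\eta\Delta)(k)}{(\xi\eta\Delta)(\kappa)},\qquad
w_2(\kappa)=\frac{2\big[(w\eta P)(\kappa)-(w\eta P)(k)\big]}{(b-a_2)C^2},
\end{equation}
together with $w_{j'}=\theta_{j'}$ and $w_j=w-w_2-w_{j'}$.

\paragraph{The stopping value.} Starting from $k$, move $\kappa$ upwards if $\nu=1$ and downwards if $\nu=-1$. Let $\tau$ be the first value at which
\begin{equation}\label{stop}
w_2=\theta_2\quad\text{or}\quad w_j=\theta_j\quad\text{or}\quad P=Q .
\end{equation}
It exists by Lemma \ref{signs}. With all functions evaluated at $\tau$, put
\[
n_2=\theta_2-w_2,\qquad n_j=\theta_j-w_j,\qquad \delta(k)=w^2-4n_2n_j .
\]
If $\delta(k)\ge0$, we call $k$ \emph{admissible} and define
\begin{equation}\label{L}
\begin{gathered}
p=\tfrac12(1+n_2-n_j-\sqrt\delta),\qquad q=\tfrac12(1-n_2+n_j-\sqrt\delta),\\
\bl=\alpha+p\xi,\qquad \bm=\beta-q\eta,\qquad
L(k)=\Big(\frac{Q-\tau\bm}{\bl},\ \frac{P-\tau\bl}{\bm}\Big).
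\end{gathered}
\end{equation}

\paragraph{The lower and upper curves.} We shall see that $\delta$ is continuous, and positive near $0$. There are two cases.
\begin{itemize}
\item[(a)] $\delta$ has a first zero $k_*\in(0,a_1)$. Then $L(k_*)$ lies on the diagonal. Take the curve $L(k)$, $0<k\le k_*$.
\item[(b)] $\delta>0$ on $(0,a_1)$. Then, as $k\to a_1$, $L(k)$ tends to a point of the hyperbola
\begin{equation}\label{hyp}
\frac1{\sigma_1-a_1}+\frac1{\sigma_2-a_1}=\frac2{\sigma_{HS}-a_1},\qquad\sigma_1,\sigma_2>a_1 .
\end{equation}
Take the curve $L(k)$, $0<k<a_1$, and continue it along \eqref{hyp} to the diagonal.
\end{itemize}
Let $\Lambda^-$ be the closure of the union of this curve and its reflection in the diagonal. Let $\Lambda^+$ be the image under $(\sigma_1,\sigma_2)\mapsto(1/\sigma_1,1/\sigma_2)$ of the curve $\Lambda^-$ of the dual data.

\begin{theorem}[The G-closure]\label{thm1}
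A symmetric matrix with eigenvalues $\sigma_1,\sigma_2$ belongs to $\G_\theta$ if and only if there are $L\in\Lambda^-$ and $M\in\Lambda^+$ such that
\[
L_1\le\sigma_1\le M_1,\qquad L_2\le\sigma_2\le M_2 .
\]
Every point of $\Lambda^\pm$ is attained. For each admissible $k$, the matrix $\diag L(k)$ minimizes $\bl^2A_{11}+\bm^2A_{22}$ over $A\in\G_\theta$.
\end{theorem}

In particular, $\sigma I\in\G_\theta$ exactly for $\sigma$ in an interval $[\sigma_-(\theta),\sigma_+(\theta)]$. By (P4), $1/\sigma_+$ is the value of $\sigma_-$ for the dual data.

\begin{theorem}[Optimal isotropic bound]\label{thm2}
If \eqref{GS} holds, then $\sigma_-=\sigma_{HS}$. Otherwise
\begin{equation}\label{iso}
\frac1{\sigma_-+\tau}=\frac p{a_2+\tau}+\frac{1-p}{a_3+\tau},
\end{equation}
where $p$ and $\tau$ are found as follows. Write
\[
u_\pm=(a_1\pm k)\sqrt{\frac{a_3\pm k}{a_2\pm k}},\qquad K=\frac{2(a_3-a_1)}{(a_3-a_2)(u_+^2+u_-^2)}.
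\]
The system
\begin{align}
2\arctan\frac{u_-}{u_+}&=(a_3-a_2)\int_k^\tau\frac{dt}{\sqrt{(a_2^2-t^2)(a_3^2-t^2)}},\label{i1}\\
p&=\theta_2+\theta_1K(a_1a_3+k^2),\label{i2}\\
p(1-p)&=\theta_1Kk(a_2-a_1)\sqrt{\frac{(a_3^2-k^2)(a_2+\tau)(a_3+\tau)}{(a_2^2-k^2)(a_2-\tau)(a_3-\tau)}}\label{i3}
\end{align}
has a solution with $0<k<a_1$ and $k<\tau<a_2$, and every such solution gives \eqref{iso}.
\end{theorem}

A laminate of finite rank is a composite obtained from the pure phases by finitely many laminations, in arbitrary directions.

\begin{theorem}[Infinite rank and transcendence]\label{thm3}
\leavevmode
\begin{enumerate}
\item If $k$ is admissible and $\theta_1\ne\rho(k)\theta_3$, no laminate of finite rank with proportions $\theta$ has the tensor $\diag L(k)$. If \eqref{GS} fails, none has the tensor $\sigma_-I$.
\item For every choice of $a_1<a_2<a_3$, the function $\theta\mapsto\sigma_-(\theta)$ is not semialgebraic. Hence the set $\{(\theta,A):A\in\G_\theta\}$ cannot be described by finitely many polynomial inequalities.
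\end{enumerate}
\end{theorem}

\section{Optimal Microstructures}\label{s4}

\subsection{The differential system}

Fix $k\in(0,a_1)$. Primes on functions denote derivatives in $\kappa$. At $\kappa=k$, direct substitution gives
\begin{equation}\label{init}
\begin{gathered}
P=a_1a_3+k^2,\quad Q=(a_1+a_3)k,\quad (\lambda_1,\mu_1)=(k,a_3),\quad(\lambda_3,\mu_3)=(k,a_1),\\
\xi=\frac{k(a_2-a_1)(a_3-a_2)}{a_2^2-k^2},\qquad \frac{\beta-a_1}{a_3-\beta}=\rho,\qquad w_1=\rho w_3,\qquad w_2=0 .
\end{gathered}
\end{equation}
In particular $P>Q$, $\xi>0$, $\nu\eta>0$ and $w_j\le\theta_j$ at $\kappa=k$.

\begin{lemma}\label{ode}
We have
\begin{gather}
P'=\alpha,\qquad Q'=\beta,\label{o1}\\
\alpha'=\frac{b\eta}{b^2-\kappa^2},\quad \mu_j'=-\frac{\kappa\eta}{b^2-\kappa^2},\quad
\beta'=-\frac{a_2\xi}{a_2^2-\kappa^2},\quad\lambda_2'=\frac{\kappa\xi}{a_2^2-\kappa^2},\label{o2}
\end{gather}
and, as long as $\xi\eta\neq0$,
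\begin{equation}\label{o3}
w\alpha'=\xi w_2',\qquad w\beta'=-\eta w_j' .
\end{equation}
\end{lemma}

\begin{proof}
Differentiation of \eqref{PQ} gives
\[
(P+Q)'=(s_2+s_j)+(r_2-r_j)=\alpha+\beta,\qquad (P-Q)'=-(r_2+r_j)-(s_2-s_j)=\alpha-\beta .
\]
This is \eqref{o1}. Differentiation of \eqref{pure} then gives $a_l\lambda_l'+\kappa\mu_l'=\beta-\mu_l$ and $a_l\mu_l'+\kappa\lambda_l'=\alpha-\lambda_l$. Taking $l=2,j$, we obtain \eqref{o2}. Consequently
\begin{equation}\label{logw}
\frac{w'}w=-\frac{\xi'}\xi-\frac{\eta'}\eta-\frac{\Delta'}\Delta=\frac{\alpha'}\xi-\frac{\beta'}\eta .
\end{equation}
Since $(b^2-\kappa^2)\alpha=bQ-\kappa P$, it follows that
\[
(w\eta P)'=w\eta P\Big(\frac{\alpha'}\xi+\frac\kappa{b^2-\kappa^2}\Big)+w\eta\alpha=\frac{w\alpha'}\xi(\eta P+\xi Q).
\]
Moreover,
\[
\eta P+\xi Q=(P+Q)(s_2-s_j)+(P-Q)(r_2-r_j)=\tfrac12(b-a_2)C^2 .
\]
This proves the first identity in \eqref{o3}. The second follows from \eqref{logw}.
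\end{proof}

By \eqref{sr}, equations \eqref{o1} form a linear system for $(P,Q)$, regular for $|\kappa|<\min(a_2,b)$.

\begin{lemma}\label{signs}
The stopping value $\tau$ exists, and $0<\tau<\min(a_2,b)$. On the closed interval $J$ with endpoints $k$ and $\tau$,
\[
\xi>0,\qquad\nu\eta>0,\qquad P\ge Q,\qquad k\le\alpha<\lambda_2\le\beta .
\]
As $\kappa$ moves from $k$ to $\tau$, the functions $\alpha$, $-\nu\beta$, $w_2$, $w_j$ and $-\nu(P-Q)$ increase with nonzero derivative. In particular, $P>Q$ on $J$ if $j=1$. The function $\delta$ is continuous in $k$, and $\bl,\bm,L$ are continuous on the set of admissible $k$.
\end{lemma}

\begin{proof}
While $\xi>0$, $\nu\eta>0$ and $P\ge Q$, we have $\beta-\alpha=\xi+2r_2>0$, and Lemma \ref{ode} gives the stated monotonicity. Before the stop, $0<w\le1$. By \eqref{w}, $|\xi\eta|\Delta$ is therefore bounded away from zero, so $\xi$ and $\eta$ keep their signs.

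If $j=3$, then $\xi,\eta\le\beta-\alpha\le\beta(k)$. Thus $\Delta$ is bounded away from zero, and the stop occurs before $\kappa=a_2$. If $j=1$, the stop occurs before $\kappa=0$, where we would have $\xi=\alpha(a_1/a_2-1)<0$.

The three conditions \eqref{stop} are met transversally. Hence $\tau$ is continuous in $k$ for each value of $j$. The value of $j$ changes only at $\theta_1=\rho(k)\theta_3$. There both choices give $\tau=k$, $n_j=0$, and the same $\delta,\bl,\bm,L$.
\end{proof}

\subsection{Laminates of infinite rank}

\begin{lemma}\label{attain}
If $k$ is admissible, then $\diag L(k)\in\G_\theta$. Moreover,
\begin{equation}\label{mean}
\alpha(\tau)\le\bl\le\bm,\qquad \nu(\beta(\tau)-\bm)\ge0 .
\end{equation}
If $\delta(k)=0$, then $P(\tau)=Q(\tau)$ and $\bl=\bm$.
\end{lemma}

\begin{proof}
\textbf{Step 1: The seed.} By \eqref{init} and Lemma \ref{mix}, laminating phases 1 and 3 in the ratio $\rho:1$ gives a state with fields $(\alpha(k),\beta(k))$, adapted at $\kappa=k$. We give it the volume $w(k)$. It contains all of phase $j'$.

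\textbf{Step 2: Growth of the core.} We claim that the state $(\alpha,\beta;(w_l/w)_l)$, which we call the core, is adapted at every $\kappa\in J$. Put
\[
\sigma_1=\frac{Q-\kappa\beta}\alpha=\frac{a_2\lambda_2}{\alpha},\qquad\sigma_2=\frac{P-\kappa\alpha}\beta=\frac{b\mu_j}{\beta}.
\]
By \eqref{pure} and Lemma \ref{ode},
\begin{align*}
w\alpha'&=\alpha(\sigma_1/a_2-1)w_2',& w(\sigma_1\alpha)'&=\kappa\eta w_j'=\alpha(b-\sigma_1)w_j',\\
w\beta'&=\beta(\sigma_2/b-1)w_j',& w(\sigma_2\beta)'&=-\kappa\xi w_2'=\beta(a_2-\sigma_2)w_2'.
\end{align*}
Therefore
\begin{equation}\label{scheme}
\begin{aligned}
w\sigma_1'&=(\sigma_1-\sigma_1^2/a_2)\,w_2'+(b-\sigma_1)\,w_j',\\
w\sigma_2'&=(a_2-\sigma_2)\,w_2'+(\sigma_2-\sigma_2^2/b)\,w_j'.
\end{aligned}
\end{equation}
Divide the interval from $k$ to $\kappa$ into steps of length $h$. At each step, laminate the current composite first with phase 2, with normal $e_1$, and then with phase $j$, with normal $e_2$. The added volumes are the increments of $w_2$ and $w_j$, which are positive. By (P3), this is a one-step scheme for \eqref{scheme} with local error $O(h^2)$, and its values stay in $[a_1,a_3]^2$. It converges as $h\to0$. The final proportions are exactly $m=(w_l/w)_l$, and $\G_m$ is closed. This proves the claim.

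\textbf{Step 3: The remaining material.} We now work at $\kappa=\tau$. Since $w=1-n_2-n_j$, we have
\[
\delta=(1+n_2-n_j)^2-4n_2=(1-n_2+n_j)^2-4n_j .
\]
Hence $p,q\ge0$, $p+q=1-\sqrt\delta$, $p(1-q)=n_2$ and $q(1-p)=n_j$. Consider the following weighted states at the corners of a rectangle.
\begin{center}
\begin{tabular}{c|c|c}
fields & material & weight\\ \hline
$(\alpha,\beta)$ & core & $(1-p)(1-q)$\\
$(\lambda_2,\beta)$ & phase 2 & $p(1-q)$\\
$(\alpha,\mu_j)$ & phase $j$ & $(1-p)q$\\
$(\lambda_2,\mu_j)$ & rotated core & $pq$
\end{tabular}
\end{center}
If $n_2n_j=0$, then $(p,q)=(n_2,n_j)$ and the last entry is absent. Otherwise $P=Q$ by \eqref{stop}. Then $(\lambda_2,\mu_j)=(\beta,\alpha)$, and the last entry is adapted by Lemma \ref{mix}. Mixing first in $\lambda$ and then in $\mu$ gives the adapted state $(\bl,\bm;\theta)$. Thus $\diag L(k)\in\G_\theta$.

If $n_2n_j=0$, all the corners used satisfy $\lambda\le\mu$, and $\delta=w^2>0$. Otherwise $\bm-\bl=(\beta-\alpha)\sqrt\delta$. The remaining assertions follow.
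\end{proof}

\subsection{The two ends of the curve}

\begin{lemma}\label{small}
For small $k$ we have $\delta(k)>0$, and $\bl/\bm\to0$ as $k\to0$.
\end{lemma}

\begin{proof}
As $k\to0$, the solution of \eqref{o1} converges near $\kappa=0$ to the solution with $(P,Q)(0)=(a_1a_3,0)$. If $j=3$, this limit has $\xi(0)=0$ and $\xi'(0)=-\eta(0)/a_3<0$. Since $\xi>0$ on $J$, we get $\tau\to0$. If $j=1$, this follows from $\tau\le k$. Thus $(P,Q)(\tau)\to(a_1a_3,0)$. For small $k$ the stop is therefore caused by $n_2n_j=0$, so $\delta=w^2>0$. Finally, \eqref{sr} shows that $\bl\to0$ while $\bm$ stays away from zero.
\end{proof}

At the other end the limiting triple is $(a_1T,a_1T,a_1)$, where $T=a_1+a_3$. Put $\gamma=a_1T/(a_1+a_2)$. Then $a_1<\gamma<T/2$ and
\[
\Theta=\frac{\gamma-a_1}{a_3-a_1}=\frac{\rho(a_1)}{1+\rho(a_1)}.
\]
For this triple, \eqref{pure} places phase 3 at $(a_1,a_1)$, phase 2 at $(\gamma,\gamma)$, and phase 1 anywhere on the line $\lambda+\mu=T$. All mixtures of these states satisfy
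\begin{equation}\label{trace}
\lambda+\mu=t(m):=\sum_l m_l\frac{2a_1T}{a_l+a_1}.
\end{equation}
For $a_1\le\lambda\le\mu$ with $\lambda+\mu<T$, write $\hat\lambda=\min(\lambda,\gamma)$ and define
\[
H(\lambda,\mu)=\begin{cases}\dfrac{(\lambda-a_1)(\mu-a_1)}{(\gamma-a_1)^2}&\text{if }\mu\le\gamma,\\[3mm]
\dfrac{\hat\lambda-a_1}{\gamma-a_1}\cdot\dfrac{T-\lambda-\mu}{T-\hat\lambda-\gamma}&\text{if }\mu\ge\gamma .\end{cases}
\]
This function is continuous, and it is nondecreasing in $\lambda$ when $\lambda+\mu$ is fixed. The laminates in the next lemma are of the kind found in \cite{GS,ACN}.

\begin{lemma}\label{arc}
Let $a_1\le\lambda\le\mu$, $\lambda+\mu=t(\theta)$ and $H(\lambda,\mu)\ge\theta_2$. Then $(\lambda,\mu;\theta)$ is adapted to $(a_1T,a_1T,a_1)$, and its tensor lies on \eqref{hyp}.
\end{lemma}

\begin{proof}
We first build a state at $(\lambda,\mu)$ with $m_2=H(\lambda,\mu)$. Mixing phases 1 and 3 gives states at $(a_1,\gamma)$ and $(\gamma,a_1)$. If $\mu\le\gamma$, mix the four corners of $[a_1,\gamma]^2$. If $\lambda\le\gamma<\mu$, mix the state just obtained at $(\lambda,\gamma)$ with phase 1 at $(\lambda,T-\lambda)$. If $\lambda>\gamma$, do the same, taking at $(\lambda,\gamma)$ the rotation of the state at $(\gamma,\lambda)$.

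There is also a state at $(\lambda,\mu)$ with $m_2=0$. Mix phase 3 with phase 1 to reach $(\lambda,a_1)$, and then add phase 1 at $(\lambda,T-\lambda)$. A convex combination of the two states has $m_2=\theta_2$, and \eqref{trace} then forces $m=\theta$. Its tensor satisfies
\[
(\sigma_1-a_1)\lambda=(\sigma_2-a_1)\mu=a_1(T-t(\theta)).
\]
Since $t(\theta)=2a_1T/(\sigma_{HS}+a_1)$, this gives \eqref{hyp}.
\end{proof}

\begin{lemma}\label{large}
If \eqref{GS} fails, then case (a) of Section \ref{s3} occurs. In case (b), $L(k)$ converges to a point of \eqref{hyp}, and the arc from that point to the diagonal consists of tensors given by Lemma \ref{arc}.
\end{lemma}

\begin{proof}
Let $k\to a_1$.

\textbf{Step 1: $\theta_1\le\rho(a_1)\theta_3$.} Here $j=3$, and \eqref{o1} is regular at $\kappa=a_1$. Since $(P-Q)(k)\to0$ and $(P-Q)'(k)\to a_1-\gamma<0$, we have $\tau\to a_1$. Hence, at $\tau$,
\[
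\alpha\to a_1,\quad\beta\to\gamma,\quad \xi,\eta\to\gamma-a_1,\quad n_2\to\theta_2,\quad w\to\theta_1/\Theta,
\]
and $\delta\to(\theta_1/\Theta+2\theta_2)^2-4\theta_2$.

If \eqref{GS} fails, then $\theta_1<\Theta(1-\theta_2)$, so this step applies and the limit of $\delta$ is negative. This proves the first assertion. In case (b), the identity $p(1-q)=n_2$ shows that the limit of $(\bl,\bm)$ satisfies $H=\theta_2$.

\textbf{Step 2: $\theta_1>\rho(a_1)\theta_3$.} Now $j=1$ for $k$ near $a_1$. On $J$ we have $k\le\alpha<\lambda_2\le\lambda_2(k)$, so $\xi$, $\beta'$ and $\beta$ are bounded. Also
\[
|\eta|\ge s_1-s_2=s_2\,\frac{a_2-a_1}{a_1+\kappa}\ge\frac{k(a_2-a_1)}{2a_1}.
\]
By \eqref{o2}, $|\alpha'|\ge c/(a_1-\kappa)$ with $c>0$ independent of $k$. Since $\alpha$ is bounded, $a_1-\tau=O(a_1-k)$. It follows that $P,Q\to a_1T$ and $\lambda_2,\beta\to\gamma$ uniformly on $J$.

By \eqref{o3}, $w_1'$ is bounded, so $w_1(\tau)\to\rho(a_1)\theta_3<\theta_1$. The stop is therefore caused by $w_2=\theta_2$, and $p=0$, $q=1-w$. Integrate $(w\alpha)'=\lambda_2w_2'+\alpha w_1'$ and use $\mu_1=2s_1-\alpha$. In the limit, where $w=\theta_2+(1+\rho(a_1))\theta_3$, we obtain
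\[
w(\bl-a_1)=\theta_2(\gamma-a_1),\qquad\bm=w\gamma+(1-w)(T-\bl).
\]
Again $H(\bl,\bm)=\theta_2$.

\textbf{Step 3: The arc.} In case (b), the limits found in both steps satisfy $\bl+\bm=t(\theta)$, as substitution shows. Moreover $(P,Q,\tau)\to(a_1T,a_1T,a_1)$. By the monotonicity of $H$, Lemma \ref{arc} applies along the whole segment from the limit of $(\bl,\bm)$ to $(t(\theta)/2,t(\theta)/2)$.
\end{proof}

\section{Proof of Optimal Bounds}\label{s5}

\subsection{Two inequalities for gradients}

Let $\av{\cdot}$ denote the average over the unit torus $\mathbb T^2$. In this subsection $\Delta$ is the Laplacian.

\begin{lemma}[Truncation]\label{trunc}
Let $f\in L^2(\mathbb T^2;\mathbb R^n)$ and $N>|\av f|$. There is $v\in H^2(\mathbb T^2;\mathbb R^n)$ such that, with $g=f+\Delta v$ and $E=\{v\ne0\}$,
\[
|g|\le N,\qquad g=N\frac v{|v|}\ \text{ on }E,\qquad \nabla^2v=0\ \text{ a.e. off }E,\qquad\int_E|f|\ge N|E| .
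\]
\end{lemma}

\begin{proof}
The convex functional $\av{\frac12|\nabla v|^2+N|v|-f\cdot v}$ is coercive on $H^1$, by Poincar\'e's inequality and $N>|\av f|$. A minimizer satisfies $-\Delta v+g=f$, where $g(x)$ is a subgradient of $N|\cdot|$ at $v(x)$. Thus $v\in H^2$ and the first two assertions hold. The third follows because the gradient of a Sobolev function vanishes a.e.\ on its zero set.

Test the equation with $v_\epsilon=v/\sqrt{|v|^2+\epsilon^2}$. As $\nabla v:\nabla v_\epsilon\ge0$, we get $\av{(f-g)\cdot v_\epsilon}\ge0$. Letting $\epsilon\to0$ gives the last assertion.
\end{proof}

Let $\bl\le\bm$, and let $U=(U_1,U_2)$ satisfy $U-(\bl x_1,\bm x_2)\in H^1(\mathbb T^2;\mathbb R^2)$. Identify $\mathbb R^2$ with $\mathbb C$ and write
\[
U_z=s+i\omega,\qquad r=|U_{\bar z}|,\qquad\lambda=s-r,\qquad\mu=s+r .
\]
Then $\lambda\le\mu$ are the eigenvalues of the symmetric part of $\nabla U$, and $|\nabla U|^2\ge\lambda^2+\mu^2$. The average of $\det\nabla U=|U_z|^2-|U_{\bar z}|^2$ depends only on $\av{\nabla U}$. Therefore
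\begin{equation}\label{moments}
\av s=\frac{\bl+\bm}2,\qquad d:=\av r-\frac{\bm-\bl}2\ge0,\qquad\av{\lambda\mu}=\bl\bm-\av{\omega^2}.
\end{equation}

\begin{lemma}\label{ineq}
Let $\alpha<\beta$ be real numbers with $\alpha<\bl$. If $\bm<\beta$, then
\begin{equation}\label{I}
\av{(\lambda-\alpha)_+(\beta-\mu)_+}\ \ge\ (\bl-\alpha)(\beta-\bm)-(\beta-\alpha)d .
\end{equation}
If $\bm>\beta$, then
\begin{equation}\label{II}
\av{(\lambda-\alpha)_+(\mu-\beta)_+}\ \ge\ (\bl-\alpha)(\bm-\beta)-\av{\omega^2}.
\end{equation}
\end{lemma}

\begin{proof}
By density we may take $U$ smooth. Put $s_0=(\alpha+\beta)/2$ and $r_0=(\beta-\alpha)/2$. We use twice that $XY\le X_+Y_+$ whenever $X+Y\ge0$.

\textbf{Proof of \eqref{I}.} Apply Lemma \ref{trunc} to $f=U_{\bar z}$ with $N=r_0$, and put $\tilde U=U+4v_z$. Then $\tilde U_{\bar z}=g$, and $\nabla\tilde U=\nabla U$ off $E$. The quantity $|U_{\bar z}|^2-|U_z-s_0|^2$ has the same average for $U$ and for $\tilde U$. Hence it has the same integral over $E$, and
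\[
\int_E\big(r^2-(s-s_0)^2-\omega^2\big)\le r_0^2|E| .
\]
Let $\psi=(\lambda-\alpha)(\beta-\mu)=(r_0-r)^2-(s-s_0)^2$. Since $\int_Er\ge r_0|E|$, we obtain $\int_E\psi\le\av{\omega^2}$. Off $E$, the two factors of $\psi$ have the sum $2(r_0-r)\ge0$. The left side of \eqref{I} is thus at least $\int_{E^c}\psi\ge\av\psi-\av{\omega^2}$. By \eqref{moments}, this last number is the right side of \eqref{I}.

\textbf{Proof of \eqref{II}.} Put $Z=U-(\alpha x_1,\beta x_2)$. Then $Z_z=s-s_0+i\omega$, $|Z_{\bar z}|\ge|r-r_0|$ and $\av{s-s_0}>0$. Choose $N>\max(s-s_0)$, and apply Lemma \ref{trunc} to the scalar function $f=s-s_0-N$. Testing the equation with $v_+$ gives $\av{|\nabla v_+|^2}=\av{(f-N)v_+}$, so $v_+=0$. Hence $\tilde s=s-s_0+\Delta v=g+N$ is nonnegative and vanishes on $E$.

The map $\tilde Z=Z+4v_{\bar z}$ satisfies $\tilde Z_z=\tilde s+i\omega$, so
\[
\av{\tilde s^2-|\tilde Z_{\bar z}|^2}=(\bl-\alpha)(\bm-\beta)-\av{\omega^2}.
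\]
On $E$ the integrand is nonpositive. Off $E$ it is at most $(s-s_0)^2-(r-r_0)^2=(\lambda-\alpha)(\mu-\beta)$, and there the two factors have the sum $2\tilde s\ge0$.
\end{proof}

\subsection{A translation depending on the field}

Fix an admissible $k$ and return to the notation of Section \ref{s3}. For $\kappa\in J$, define
\[
B_\kappa(\lambda,\mu)=2(Q\lambda+P\mu-\kappa\lambda\mu)-R,\qquad R(\kappa)=2\int_k^\kappa\alpha\beta .
\]
By \eqref{o1},
\begin{equation}\label{dB}
\partial_\kappa B_\kappa=2(\lambda-\alpha)(\beta-\mu).
\end{equation}
For $\kappa<a_l$, the function $B_\kappa-a_l(\lambda^2+\mu^2)$ is strictly concave. Its maximum is attained at $(\lambda_l,\mu_l)$ and equals $Q\lambda_l+P\mu_l-R$. Let $c_l$ be this maximum at $\kappa=k$. By \eqref{dB}, \emph{for $l=2$ and $l=j$ the maximum equals $c_l$ for every $\kappa\in J$.}

By Lemma \ref{signs}, the open quadrants
\[
D_\kappa=\{(\lambda,\mu):\lambda>\alpha(\kappa),\ \nu(\beta(\kappa)-\mu)>0\}
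\]
shrink strictly as $\kappa$ moves from $k$ to $\tau$. For $F=(\lambda,\mu)$, let $\kappa(F)$ be the last value in $J$ for which $F\in\overline{D_\kappa}$, and put $\kappa(F)=k$ if there is none. This is a continuous function of $F$. Our translation is
\begin{equation}\label{V}
V(F)=B_{\kappa(F)}(F)=B_k(F)+2\int_J(\lambda-\alpha)_+\big(\nu(\beta-\mu)\big)_+\,|d\kappa| .
\end{equation}
The second equality follows from \eqref{dB}. Differentiation under the integral shows that $V$ is $C^1$, and that $\nabla V(F)=\nabla B_\kappa(F)$ with $\kappa=\kappa(F)$.

\begin{lemma}\label{below}
For $l=1,2,3$ and $\lambda\le\mu$,
\[
V(\lambda,\mu)\le a_l(\lambda^2+\mu^2)+c_l .
\]
For $l=j'$ the inequality is strict in $D_k$.
\end{lemma}

\begin{proof}
For $l=2,j$, the inequality holds for every $B_\kappa$. For $l=j'$, it holds outside $D_k$, where $V=B_k$.

The function $V-a_{j'}(\lambda^2+\mu^2)$ tends to $-\infty$ at infinity in the half-plane $\lambda\le\mu$. Indeed, if $j=3$, then $D_k$ meets this half-plane in a bounded set and $k<a_1$. If $j=1$, then $\kappa\le k<a_3$ on $J$. So this function attains its maximum over the half-plane. It suffices to show that no maximum point $F$ lies in $D_k$.

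Suppose that $F=(s-r,s+r)$ does, with $r\ge0$. Put $\kappa=\kappa(F)$, so that $F\in\overline{D_\kappa}$. The first-order conditions in $s$ and $r$ read
\[
P+Q=2(a_{j'}+\kappa)s,\qquad P-Q\le2(a_{j'}-\kappa)r,
\]
with equality in the second if $r>0$. Since $P\ge Q$, equality also holds if $r=0$. Note that $P+Q>0$ by Lemma \ref{signs}.

If $j'=1$, then $s>s_2$. Also $r\ge r_2$: this is trivial if $P=Q$, and otherwise $\kappa<a_1$ and $r=r_1>r_2$. Thus $\mu>\beta$. If $j'=3$, then $s<s_2$ and $r\le r_2$, so $\mu<\beta$. In both cases $F\notin\overline{D_\kappa}$, a contradiction.
\end{proof}

\begin{lemma}[Optimal energy bound]\label{bound}
For every probability vector $m$ and every $A\in\G_m$,
\begin{equation}\label{main}
\bl^2A_{11}+\bm^2A_{22}+\sum_lm_lc_l\ \ge\ B_\tau(\bl,\bm).
\end{equation}
Equality holds for $m=\theta$ and $A=\diag L(k)$. Also, each tensor of Lemma \ref{arc} minimizes $\lambda^2A_{11}+\mu^2A_{22}$ over $\G_\theta$, with $(\lambda,\mu)$ as in that lemma.
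\end{lemma}

\begin{proof}
\textbf{Step 1: The inequality.} It suffices to consider a periodic mixture $a(x)$. Let $U$ solve its cell problems with mean gradient $\diag(\bl,\bm)$. By Lemma \ref{below},
\begin{equation}\label{chain}
\bl^2A_{11}+\bm^2A_{22}+\sum m_lc_l=\av{a|\nabla U|^2}+\sum m_lc_l\ \ge\ \av{V(\lambda,\mu)}.
\end{equation}
By \eqref{moments},
\[
\av{B_k}=B_k(\bl,\bm)+2(P-Q)(k)\,d+2k\av{\omega^2}.
\]
By \eqref{mean}, $V(\bl,\bm)=B_\tau(\bl,\bm)$, and $(\bl,\bm)\in D_\kappa$ for all $\kappa\in J\setminus\{\tau\}$. We may therefore apply Lemma \ref{ineq} under the integral in \eqref{V}. Using $(P-Q)'=\alpha-\beta$, we find
\begin{equation}\label{final}
\av V-B_\tau(\bl,\bm)\ \ge\ \begin{cases}2(P-Q)(\tau)\,d+2k\av{\omega^2}&\text{if }j=3,\\[1mm] 2(P-Q)(k)\,d+2\tau\av{\omega^2}&\text{if }j=1.\end{cases}
\end{equation}
Both expressions are nonnegative. This proves \eqref{main}.

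\textbf{Step 2: The equality.} For an adapted state $(\lambda,\mu;m)$, the energy is $\lambda^2\sigma_1+\mu^2\sigma_2=Q\lambda+P\mu-2\kappa\lambda\mu$. Equality in \eqref{main} thus amounts to the affine relation
\begin{equation}\label{aff}
\sum m_lc_l=Q\lambda+P\mu-R
\end{equation}
for the final state of Lemma \ref{attain}, at $\kappa=\tau$. This relation holds for phases 2 and $j$ at every $\kappa\in J$. At $\kappa=k$ it holds for all three phases, hence for the seed. It persists for the core, since \eqref{o1} and \eqref{o3} give
\[
\big(w(Q\alpha+P\beta-R)\big)'=(Q\lambda_2+P\beta-R)w_2'+(Q\alpha+P\mu_j-R)w_j'=c_2w_2'+c_jw_j' .
\]
It is preserved by rotation when $P=Q$, and by convex combinations. So it holds for the final state.

\textbf{Step 3: The arc.} Here the classical translation $B=2a_1T(\lambda+\mu)-2a_1\lambda\mu$ suffices. For each $l$, the function $B-a_l(\lambda^2+\mu^2)$ is concave, and it attains its maximum $c_l$ at the solutions of \eqref{pure}. By \eqref{moments}, $\av B$ is at least the value of $B$ at the mean field. This gives \eqref{main} with $B$ in place of $B_\tau$. The states of Lemma \ref{arc} satisfy \eqref{aff} with $R=0$, so they give equality.
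\end{proof}

\section{Optimality of the Region}\label{s6}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\mathcal D=\{\sigma\in\mathbb R^2:\diag\sigma\in\G_\theta\}$. By Section \ref{s4}, $\Lambda^-$ is a compact, connected and symmetric subset of $\mathcal D$. By Lemma \ref{bound}, each of its points minimizes over $\mathcal D$ a nonzero linear form with nonnegative coefficients. For points added by the closure, normalize the forms and pass to a limit.

Comparison with $(\overline a,\underline a)\in\mathcal D$ gives $\bm^2(L_2(k)-\underline a)\le\bl^2\,\overline a$. By Lemma \ref{small}, $\Lambda^-$ therefore contains a point $(\ell,\underline a)$, and also $(\underline a,\ell)$.

\textbf{Necessity.} Let $\sigma\in\mathcal D$. We look for $L\in\Lambda^-$ with $L\le\sigma$ in both coordinates. If $\max(\sigma_1,\sigma_2)\ge\ell$, one of the two points just found will do. Otherwise $(\sigma_1-L_1)-(\sigma_2-L_2)$ has opposite signs at these two points. By connectedness, there is $L\in\Lambda^-$ with $\sigma-L=(t,t)$ for some $t\in\mathbb R$. The minimizing property of $L$ gives $t\ge0$. Applying this to the dual data, we obtain $M\in\Lambda^+\subset\mathcal D$ with $\sigma\le M$.

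\textbf{Sufficiency.} Let $L\le\sigma\le M$. Then $\sigma\in[\underline a,\overline a]^2$. The four points $L$, $M$, $(\overline a,\underline a)$, $(\underline a,\overline a)$ of $\mathcal D$ occupy the four closed quadrants centred at $\sigma$. This remains true in the coordinates $(1/\sigma_1,\sigma_2)$, in which $\mathcal D$ is compact and convex by (P3). No line can strictly separate $\sigma$ from these four points. Hence $\sigma\in\mathcal D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
\textbf{Step 1: The Hashin--Shtrikman range.} Put $f=t(\theta)/2$. If $f\ge\gamma$, then $H(f,f)=(T-2f)/(T-2\gamma)\ge\theta_2$. If $f\le\gamma$, then $H(f,f)=(\theta_2+\theta_1/(2\Theta))^2$, which is at least $\theta_2$ under \eqref{GS}. Lemmas \ref{arc} and \ref{bound} give $\sigma_-=\sigma_{HS}$.

\textbf{Step 2: The equations.} Take the formulas \eqref{PQ} and \eqref{w} with $j=3$ and $w(k)=\theta_1(1+1/\rho)$. Equation \eqref{i1} says that $\phi(\tau)=0$. At such a point,
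\[
P=Q=\tfrac C2\sqrt{(a_2+\tau)(a_3+\tau)},\qquad\alpha=\frac P{a_3+\tau},\qquad\beta=\frac P{a_2+\tau},\qquad\xi=\eta=\beta-\alpha .
\]
By \eqref{init}, $(w\eta)(k)=\theta_1(a_3-a_1)$. Substitution in \eqref{w} shows that \eqref{i2} and \eqref{i3} say, respectively,
\[
p=\theta_2+\tfrac12w(\tau)-w_2(\tau),\qquad p(1-p)=\tfrac12w(\tau).
\]
Together they are equivalent to
\begin{equation}\label{sq}
n_2=p^2,\qquad n_3=(1-p)^2 .
\end{equation}

\textbf{Step 3: Existence.} If \eqref{GS} fails, Lemma \ref{large} provides $k_*$ with $\delta(k_*)=0$. Then $P(\tau)=Q(\tau)$, so $j=3$ and $\phi(\tau)=0$. Also $q=1-p$, which gives \eqref{sq}.

\textbf{Step 4: Every solution gives the bound.} This step does not use the failure of \eqref{GS}. Given a solution, $\phi$ decreases from $\phi(k)<\pi/2$ to $0$ on $[k,\tau]$. Hence $\eta>0$ on this interval. By \eqref{o2}, $\xi'<0$ at any zero of $\xi$. Since $\xi(\tau)>0$, there is no such zero. Thus $w>0$, so $0<p<1$, and $w_2,w_3$ increase. By \eqref{sq} they stay below $\theta_2,\theta_3$.

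It follows that the construction of Section \ref{s3} at this $k$ selects $j=3$, stops at $\tau$, and has $\delta=0$. Lemma \ref{bound} shows that $L(k)=(\sigma_-,\sigma_-)$. Finally, $(\sigma_-+\tau)\bl=P$ and $\bl=p\beta+(1-p)\alpha$, which is \eqref{iso}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
\textbf{Part 1.} The hypothesis $\theta_1\ne\rho(k)\theta_3$ means that $\tau\neq k$. This holds in particular for the solution in Theorem \ref{thm2}. Suppose that a laminate of finite rank attains $\diag L(k)$. Under the mean field $\diag(\bl,\bm)$, its field takes finitely many values. Their distribution arises from finitely many rank-one splittings, so it is a limit of distributions of uniformly bounded periodic gradients with the same mean \cite{Mu}. Hence \eqref{moments}, Lemma \ref{ineq}, \eqref{chain} and \eqref{final} hold for it, with $\av\cdot$ a finite weighted sum.

Equality in \eqref{main} requires equality in \eqref{chain}. By Lemma \ref{below}, the values in phase $j'$ then lie outside $D_k$. So the total weight $\pi_\kappa$ of the values in $D_\kappa$ is less than $1$.

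Let $\mathcal I(\alpha,\beta)\ge0$ be the left side minus the right side of \eqref{I} if $j=3$, and of \eqref{II} if $j=1$. For all but finitely many $\kappa$ in the interior of $J$, no value of the field has $\lambda=\alpha(\kappa)$ or $\mu=\beta(\kappa)$. Near such a point $(\alpha(\kappa),\beta(\kappa))$, the function $\mathcal I$ is affine in each variable, and its mixed derivative is $\nu(1-\pi_\kappa)\ne0$. It cannot have a local minimum there, so $\mathcal I(\alpha(\kappa),\beta(\kappa))>0$. Then \eqref{final} is strict, a contradiction.

\textbf{Part 2.} For $k$ near $a_1$, equation \eqref{i1} defines an analytic function $\tau(k)$. For $p$ near $1/2$, equations \eqref{i2} and \eqref{i3} then determine proportions $\theta$. They are positive, because at $(k,p)=(a_1,1/2)$ they are $\theta_1=\Theta/2$ and $\theta_2=1/4$. The corresponding mean field is $f=p\beta(\tau)+(1-p)\alpha(\tau)$. By Step 4 above and Lemma \ref{bound},
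\[
\inf_m\Big[2f^2\sigma_-(m)+\sum_lm_lc_l\Big]=B_\tau(f,f)=4P(\tau)f-2\tau f^2-R(\tau)
\]
for all $k<a_1$ near $a_1$ and all $f$ near $(a_1+\gamma)/2$.

Suppose that $\sigma_-$ is semialgebraic. The $c_l$ are rational in $k$, so the left side is semialgebraic in $(k,f)$ by the Tarski--Seidenberg theorem. Taking a second difference in $f$, we see that $\tau(k)$ is algebraic on an interval.

Then $k$, $\tau$, $\Delta(k)$, $\Delta(\tau)$ and $\zeta=u_-/u_+$ are meromorphic functions on one compact Riemann surface. Differentiating \eqref{i1}, we obtain on this surface
\[
\frac{2\,d\zeta}{1+\zeta^2}=(a_3-a_2)\Big(\frac{d\tau}{\Delta(\tau)}-\frac{dk}{\Delta(k)}\Big).
\]
The right side has no poles, since both terms are pullbacks of the holomorphic differential $dt/y$ on the elliptic curve $y^2=(a_2^2-t^2)(a_3^2-t^2)$. The function $\zeta$ is not constant, so it takes the value $i$, and the left side has a pole there. This is a contradiction.
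\end{proof}

\section{Application in Calculus of Variations}\label{s7}

Consider an optimal design problem with three materials and any finite number of loads. Let $g_1,\dots,g_n\in H^{-1}(\Omega)$, let $\mathcal F$ be continuous on $L^2(\Omega)^n$, and let $\ell_1,\ell_2,\ell_3$ be the prices of the materials. Put
\[
\mathcal J(m,A)=\mathcal F(u_1,\dots,u_n)+\sum_l\ell_l\int_\Omega m_l\,dx,
\]
where $u_i\in H^1_0(\Omega)$ solves $-\operatorname{div}(A\nabla u_i)=g_i$. Classical designs are the pairs $m=(\chi_1,\chi_2,\chi_3)$, $A=\sum a_l\chi_lI$ given by partitions of $\Omega$. The usual relaxation by homogenization now has an explicit constraint set.

\begin{corollary}
The infimum of $\mathcal J$ over classical designs equals its minimum over all measurable pairs $(m,A)$ with the following property. For a.e.\ $x$, $m(x)$ is a probability vector and $A(x)$ is a symmetric matrix satisfying the inequalities of Theorem \ref{thm1} with $\theta=m(x)$. Where a proportion vanishes, these are replaced by the two-phase bounds of \cite{LC,MT}.
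\end{corollary}

\begin{proof}
By (P1) and Theorem \ref{thm1}, these pairs are exactly the limits of classical designs under weak* convergence of $m$ and $H$-convergence of $A$. Every sequence of classical designs has a subsequence converging in this sense. Along it the states converge in $L^2$, and so $\mathcal J$ converges to its value at the limit.
\end{proof}

\end{document}
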